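\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\red}{\mathrm{red}}

\begin{document}
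\title{De Jong's theorem for stacks with linearly reductive stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend desingularization by alterations to Artin stacks whose stabilizers in positive characteristic contain no copy of $\GG_a$. For stacks with linearly reductive stabilizers, and for stacks with good moduli spaces, the degree of the alteration is divisible only by residue characteristics of the base. We also obtain log smooth reduction, and resolution by a modification in some cases of transcendence degree at most three.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{De Jong's theorem}
By a theorem of de Jong \cite[Theorem 4.1]{dJ96}, any variety $X$ admits an \emph{alteration} $X'\to X$, that is, a proper, surjective and generically finite morphism, whose source is regular. Suppose now that an algebraic group $G$ acts on $X$. \emph{Can the alteration be chosen so that the action lifts to $X'$?} More generally, does an Artin stack admit a representable alteration by a regular stack?

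In characteristic zero the answer is positive because resolution of singularities is functorial for smooth morphisms. De Jong's construction depends on choices of projections and of sections, so it does not descend from a smooth covering.

\subsection{The setting}\label{setting}
We answer the question under a condition on the stabilizers. Call an affine algebraic group $G$ over an algebraically closed field \emph{toral} if it contains no copy of $\GG_a$, and \emph{strictly toral} if its identity component is diagonalizable. In positive characteristic every linearly reductive group is strictly toral. We work in the following generality.
\begin{enumerate}
\item The base $S$ is a separated excellent noetherian scheme of dimension at most three, for instance the spectrum of a field, of $\ZZ$ or of $\ZZ_p$.
\item Our stacks are of finite type over $S$ and have affine diagonal. They need not be separated, be global quotients or possess moduli spaces.
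\item The stabilizers may be non-reduced and may have any dimension and any number of components.
\end{enumerate}
Let $\cP$ be the set of primes that are not invertible on $S$. A \emph{$\cP$-alteration} is an alteration whose degree is a product of primes from $\cP$.

\subsection{The main result}

\begin{theorem}[See Theorem \ref{mainth}]\label{intromain}
Let $\cX$ be an integral algebraic stack of finite type over $S$ with affine diagonal, and let $\cZ\subsetneq\cX$ be a closed substack.

(i) If the stabilizers at the closed points of positive characteristic are toral, then there is a projective alteration $h\colon\cX'\to\cX$ such that $\cX'$ is regular and $h^{-1}(\cZ)$ is the support of an snc divisor.

(ii) If these stabilizers are strictly toral, then $h$ can be chosen to be a $\cP$-alteration that preserves the generic stabilizer. This applies whenever $\cX$ has linearly reductive stabilizers or has a good moduli space.
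\end{theorem}

The morphism $h$ is representable. Thus a variety with a torus action in characteristic $p$ has a regular alteration of $p$-power degree on which the same torus acts, with no need to pass to an isogenous one; see Corollary \ref{actioncor}.

\subsection{Comparison with the literature}
De Jong treated actions of finite groups in \cite{dJ96,dJ97}. A stack with quasi-finite diagonal has a finite covering by a scheme \cite[Theorem 2.7]{EHKV}, so for such stacks part (i) is a consequence of the theorem for schemes. That argument does not control the degree, and it is unavailable once a stabilizer has positive dimension. For schemes, control of the degree is due to Gabber \cite[Expos\'e X]{IT} and, in the form used here, to Temkin \cite{Te17}. We know of no earlier alteration theorem for singular stacks with positive-dimensional stabilizers in this generality. The canonical reduction of stabilizers of Edidin and Rydh \cite{ER} removes unstable points, so it does not produce a proper morphism to the given stack.

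The idea of making a variety with a torus action toroidal by resolving a model of its field of invariants is known. It goes back to \cite{KKMS} in complexity one, and it was carried out in characteristic zero by Liendo and S\"u\ss\ \cite{LS}, using the polyhedral divisors of Altmann and Hausen \cite{AH}. We apply this idea to the charts furnished by the local structure theorems of Alper, Hall, Halpern-Leistner and Rydh \cite{AHR20,AHR19,AHHR}. The field of invariants of a chart is a finite extension of that of the stack, and it may be wildly ramified. Temkin's tame distillation \cite{Te17} lets us find one model that serves all charts at once.

A resolution procedure in positive characteristic is proposed in the recent preprint \cite{Ti}. We make no use of it.

\subsection{Further directions}
We do not treat stabilizers containing $\GG_a$ in positive characteristic. Our method does not apply to them, since the structure theorem below is then false; see Example \ref{examples}(ii). It would also be interesting to control the degree in part (i) of Theorem \ref{intromain}.

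\subsection{Auxiliary results}
The following results are proved along the way or by the same method.

\subsubsection{The structure theorem}
An integral stack $\cX$ is generically a gerbe over a field $K$. To a proper model $Y$ of a finite extension of $K$ we attach in \S\ref{models} an alteration $\cX_Y\to\cX$, namely the normalized closure of the graph in $\cX\times_SY$.

\begin{theorem}[See Theorem \ref{structureth} and Proposition \ref{existprop}]
Assume that $\cX$ is normal and integral and that all its stabilizers are strictly toral. Then there exist a regular model $Y$, an snc divisor $D\subset Y$ and a divisor $\cB_Y\subset\cX_Y$ such that $\cX_Y\to\cX$ is a $\cP$-alteration and $(\cX_Y,\cB_Y)\to(Y,D)$ is log smooth.
\end{theorem}

This also yields log smooth reduction over an alteration of the base, see Theorem~\ref{logsmoothth}.

\subsubsection{Resolution}
Sometimes no extension of $K$ is needed, and then the dimension of the stabilizers plays no role in resolution of singularities.

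\begin{theorem}[See Theorem \ref{resth}]
Let $\cX$ be an integral stack over an algebraically closed field $k$ of positive characteristic, and assume that $K$ has transcendence degree at most three over $k$. If $\cX$ has a good moduli space which is a separated scheme, or is the quotient of a variety by a torus, then $\cX$ has a resolution of singularities.
\end{theorem}

\section{Stacks with toral stabilizers}
In this section we describe charts by torus quotients, and we reduce the toral case to the strictly toral one.

\subsection{Definitions}

\subsubsection{Conventions}
From now on $S$ is any separated excellent noetherian scheme; the bound on its dimension will be stated when it is needed. A \emph{stack} is an algebraic stack of finite type over $S$ with affine diagonal. Stabilizers are taken at geometric points.

An \emph{alteration} is a proper, surjective and representable morphism of integral stacks which is finite over a dense open substack. It is a \emph{modification} if its degree is one, and it is \emph{projective} if it has a relatively ample line bundle. An \emph{snc divisor} on a regular stack is a normal crossings divisor whose irreducible components are regular.

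\subsubsection{Toral groups}
A smooth connected affine group containing no $\GG_a$ is a torus. Hence $G$ is toral if and only if $(G^0)_\red$ is a torus. Being toral and being strictly toral are inherited by subgroups, and therefore by the source of a representable morphism. By Nagata's theorem, a group in characteristic $p>0$ is linearly reductive if and only if it is strictly toral and the order of $G/G^0$ is prime to $p$.

\subsubsection{The generic gerbe}
An integral stack $\cX$ has a dense open substack which is a gerbe over an integral affine scheme of finite type over $S$, see \cite[{\tt tag/06RC}]{stacks}. The function field $K$ of that scheme will be called the \emph{field of invariants} of $\cX$. The residual gerbe $\cG_K$ at the generic point is smooth over $K$. For an extension $L/K$ we set $\cG_L=\cG_K\otimes_KL$. This is a regular stack with one point.

\subsection{Charts}

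\subsubsection{The local structure theorem}
We use the following case of the local structure theory. It is \cite[Theorem 1.1]{AHR20} for \'etale charts over an algebraically closed field. For an arbitrary base and for syntomic charts see \cite{AHR19} and \cite[\S5]{AHHR}.

\begin{theorem}\label{localth}
Let $x$ be a point of a stack $\cX$, with residual gerbe $\cG_x$. Let $H$ be a diagonalizable group over a finite extension of the residue field of $x$, and let $c_0\colon BH\to\cG_x$ be a finite syntomic morphism. Then there exist an affine scheme $W$ with an action of a split torus $T$ and a representable, separated and syntomic morphism $c\colon[W/T]\to\cX$ whose pullback to $\cG_x$ is $c_0$. If $c_0$ is \'etale, then $c$ can be chosen \'etale.
\end{theorem}

\subsubsection{Existence of charts}
By a \emph{chart} we mean a representable, separated, flat and quasi-finite morphism $[W/T]\to\cX$, where $W$ is affine and $T$ is a split torus. Any $T$-stable open subset of $W$ is a union of principal open subsets defined by homogeneous elements. So any open substack of a chart is covered by charts.

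\begin{lemma}\label{chartlem}
A point of $\cX$ has a toral (resp.\ strictly toral) stabilizer if and only if it lies in the image of a chart (resp.\ of an \'etale chart). In particular, both conditions are open.
\end{lemma}
\begin{proof}
Assume that the stabilizer of $x$ is strictly toral. Over a finite separable extension of the residue field, $\cG_x$ becomes $BG$ with $H=G^0$ diagonalizable. Then $BH\to\cG_x$ is finite \'etale, and Theorem \ref{localth} applies.

If the stabilizer is toral, then over a finite extension $\cG_x$ becomes $BG$ with $H=(G^0)_\red$ a split torus. The finite scheme $G/H$ is a local complete intersection, because $G$ is one and $G\to G/H$ is smooth. Hence $BH\to\cG_x$ is finite syntomic. We apply Theorem \ref{localth} and restrict $c$ to its quasi-finite locus, which is open and contains the fiber over $x$.

Conversely, let $w$ be a geometric point of a chart, with stabilizer $H$, and let $G$ be the stabilizer of its image. Then $H$ is a diagonalizable subgroup of $G$, and $G/H$ is a subscheme of a fiber of the chart. So $G/H$ is finite and $(G^0)_\red\subseteq H$. If the chart is \'etale, then $G/H$ is \'etale and $G^0\subseteq H$.
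\end{proof}

\subsection{Reduction to diagonalizable stabilizers}
The next argument is the usual construction of a finite covering over which a quasi-finite flat covering has local sections.

\begin{proposition}\label{coverprop}
Let $\cX$ be an integral stack and let $\cX^\circ$ be a non-empty open substack with toral stabilizers. Then there is a finite alteration $\cX'\to\cX$ such that the points of $\cX'$ over $\cX^\circ$ have diagonalizable stabilizers.
\end{proposition}
\begin{proof}
Let $\cW\to\cX$ be a finite disjoint union of charts whose image is $\cX^\circ$. Choose a finite extension $L/K$ and an $L$-point of $\cG_K$, with stabilizer $G$. The $L$-scheme $F=\cW\times_\cX\Spec L$ is finite. Enlarging $L$, we can assume that $H=(G^0)_\red$ is a torus and that $F_\red$ is a disjoint union of copies of $\Spec L$. Since $H$ is smooth and connected, it preserves $F_\red$ and acts trivially on it. Therefore
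\begin{equation}\label{split}
(\cW\times_\cX BH)_\red=[F_\red/H]=\coprod BH.
\end{equation}

The morphism $BH\to\cG_K$ is finite and flat, and its source is regular. Let $\cX'$ be the normalization of $\cX$ in $BH$. By excellence it is finite over $\cX$. It is normal and integral, and its generic gerbe is $BH$.

Let $\cV$ be an irreducible component of $\cW\times_\cX\cX'$, with its reduced structure. By flatness $\cV$ dominates $\cX'$, and by \eqref{split} the morphism $\cV\to\cX'$ is birational. It is also representable, separated and quasi-finite. Zariski's main theorem, applied on a smooth covering of $\cX'$, shows that it is an open immersion. The substacks $\cV$ cover the preimage of $\cX^\circ$. Each of them is finite over $\cW$, so its stabilizers are subgroups of tori.
\end{proof}

\section{The structure theorem}\label{structuresec}

\subsection{Log regular pairs}

\subsubsection{Basic facts}\label{logfacts}
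Let $X$ be a scheme, let $D\subset X$ be a nowhere dense closed subset, and let $j$ be the inclusion of its complement. The pair $(X,D)$ is \emph{log regular} if $\cO_X\cap j_*\cO^\times_{X\smallsetminus D}$ is a log regular fs log structure in the \'etale topology. We need the following facts from \cite{Ka89}, \cite[4.1, 8.2, 11.6]{Ka94} and \cite[\S2]{Ni}.

(a) A log regular scheme is normal, and the open subset on which its log structure is trivial is dense. The log structure is recovered from this subset as above, and its associated sheaf of groups is $j_*\cO^\times$.

(b) An fs log scheme which is log smooth over a log regular one is log regular.

(c) Let $Q$ be an fs chart on $X$, and let $Q\to P$ be a homomorphism of fs monoids such that $Q^{\rm gp}\to P^{\rm gp}$ is injective with free cokernel. Then $X\otimes_{\ZZ[Q]}\ZZ[P]$ is log smooth over $X$.

We also need Abhyankar's lemma, see \cite[Theorem 7.6]{Il}.

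(d) Let $Y$ be regular and let $D\subset Y$ be an snc divisor. The normalization of $Y$ in a finite \'etale covering of $Y\smallsetminus D$ which is tamely ramified along $D$ is log \'etale over $(Y,D)$.

For stacks, log regularity and log smoothness are tested on smooth coverings.

\subsubsection{Toroidal resolution}
A log regular pair $(X,D)$ is resolved by a sequence of normalized blowings up which is log \'etale, is trivial over $X\smallsetminus D$, and commutes with smooth surjective morphisms; see \cite[Expos\'e VIII, \S3.4]{IT}. By this functoriality the construction applies to stacks.

\begin{lemma}\label{toroidallem}
For any integral log regular pair $(\cX,\cB)$ there is a projective log \'etale modification $(\cX',\cB')\to(\cX,\cB)$ such that $\cX'$ is regular and the preimage $\cB'$ of $\cB$ is an snc divisor.
\end{lemma}
\begin{proof}
The resolution descends from a smooth presentation and gives a regular stack with a normal crossings divisor. To make the components regular, blow up the strict transforms of the loci with at least $i$ branches, for decreasing $i$. This is the barycentric subdivision, so it is log \'etale.
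\end{proof}

\subsection{Models}

\subsubsection{The alteration attached to a model}\label{models}
Let $\cX$ be an integral stack with field of invariants $K$. A \emph{model} is an integral proper $S$-scheme $Y$ whose function field $L$ is a finite extension of $K$, compatibly with the morphisms to $S$. A projective model $Y_0$ with function field $K$ exists, since an affine scheme of finite type over $S$ admits an immersion into some $\mathbb{P}^n_S$.

We define $\cX_Y$ to be the normalization of the closure of $\cG_L$ in $\cX\times_SY$. Its generic gerbe is $\cG_L$. The projection $\cX_Y\to\cX$ is an alteration of degree $[L:K]$ that preserves the generic stabilizer, and it is projective if $Y$ is projective over $S$. The construction commutes with restriction to open substacks of $\cX$.

\subsubsection{The field of a chart}
For the rest of Section \ref{structuresec}, except in Example \ref{examples}, we assume that $\cX$ is normal and that all its stabilizers are strictly toral. Fix finitely many \'etale charts covering $\cX$. For each of them, say $c\colon[W/T]\to\cX$, the scheme $W$ is smooth over $\cX$ and hence normal. Its connected components are $T$-stable. Refining the covering, we can thus assume that $W=\Spec A$ is integral and maps to an affine open subscheme $S_c\subseteq S$.

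The ring $A$ is graded by the character lattice of $T$. Let $B$ be obtained from $A$ by inverting all non-zero homogeneous elements. Its part of degree zero is a field $K_c$, and the degrees occurring in $B$ form a subgroup $M_c$ of the lattice. Since $M_c$ is free, we can choose a homomorphism $m\mapsto\chi^m$ from $M_c$ to $B^\times$ with $\chi^m$ homogeneous of degree $m$. This identifies $B$ with the group algebra $K_c[M_c]$. The elements of $K$ pull back to invariant rational functions on $W$, so $K\subseteq K_c$.

\begin{lemma}\label{fieldlem}
The extension $K_c/K$ is finite and separable.
\end{lemma}
\begin{proof}
The scheme $W_K=W\times_\cX\cG_K$ is smooth over $K$ and has function field $\Frac A$. So $K_c/K$ is finitely generated and separable. Since $c$ is \'etale and representable, every point of $[W/T]$ over the generic point of $\cX$ is a generic point. Hence $[W_K/T]$ has a single point. An element of $K_c$ transcendental over $K$ would define a dominant invariant morphism from a $T$-stable open subset of $W_K$ to $\mathbb{A}^1_K$, and then $[W_K/T]$ would have infinitely many points.
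\end{proof}

\subsubsection{The coefficients of a chart}\label{coefficients}
Choose non-zero homogeneous generators of the $\cO(S_c)$-algebra $A$, and write them as
$$a_i=f_i\chi^{m_i},\qquad f_i\in K_c^\times,\quad m_i\in M_c,\quad 1\le i\le r.$$
The degrees $m_1,\dots,m_r$ generate the group $M_c$. The image in $\cX$ of the zero locus of $a_1\cdots a_r$ is constructible, and it misses the generic point by the proof of Lemma~\ref{fieldlem}. So we can fix a dense open substack $\cU\subseteq\cX$ such that, for each of our charts, $a_1,\dots,a_r$ are invertible on the preimage of $\cU$. Any smaller dense open substack would do as well.

Having fixed $\cU$, choose for each chart a non-zero homogeneous element
$$a_0=f_0\chi^{m_0}\in A$$
vanishing outside the preimage of $\cU$. We call $f_0,\dots,f_r$ the \emph{coefficients} of the chart.

\subsubsection{Adapted models}\label{adapted}
Let $Y$ be a regular model with function field $L$, let $D\subset Y$ be an snc divisor, and set $V=Y\smallsetminus D$. For a chart $c$, let $Y_c$ be the normalization of $Y$ in the \'etale $L$-algebra $K_c\otimes_KL$, and let $V_c\subseteq Y_c$ be the preimage of $V$. We say that $(Y,D)$ is \emph{adapted} if the following conditions hold for each of our charts:
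\begin{itemize}
\item[(A1)] $V_c\to V$ is \'etale, and the coefficients of $c$ are units on $V_c$;
\item[(A2)] $Y_c\to Y$ is tamely ramified along $D$.
\end{itemize}
We denote by $\cB_Y\subset\cX_Y$ the union of the preimages of $\cX\smallsetminus\cU$ and of $D$.

\subsection{Log smoothness}

\begin{theorem}\label{structureth}
If $(Y,D)$ is adapted, then the pair $(\cX_Y,\cB_Y)$ is log regular and is log smooth over $(Y,D)$.
\end{theorem}
\begin{proof}
The schemes $W_Y=W\times_\cX\cX_Y$ form a smooth covering of $\cX_Y$, so we can work with one chart $c$. Everything takes place over $S_c$, and we restrict $Y$ to $S_c$ without changing the notation.

Step 1. \emph{The ring of $W_Y$.} Closure commutes with flat base change, and normalization commutes with smooth base change. Hence $W_Y$ is the normalization of the closure of $W_K\otimes_KL$ in $W\times_SY$. Its ring of rational functions is $E=\Frac(A)\otimes_KL$, which is the total ring of fractions of $(K_c\otimes_KL)[M_c]$. Over an affine open subscheme $\Spec C\subseteq Y$, the ring of $W_Y$ is the integral closure of $C[a_1,\dots,a_r]$ in $E$. It contains the integral closure $C'$ of $C$ in $K_c\otimes_KL$. Thus $W_Y\to Y$ factors through $Y_c$, and over $\Spec C'$ the ring of $W_Y$ is the integral closure of
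$$C'[f_1\chi^{m_1},\dots,f_r\chi^{m_r}]$$
in $E$. This description is compatible with \'etale localization on $Y_c$.

Step 2. \emph{A monoid.} By (A1), (A2) and \S\ref{logfacts}(d), the pair $(Y_c,Y_c\smallsetminus V_c)$ is log \'etale over $(Y,D)$, and so it is log regular. Localize for the \'etale topology at a geometric point of $Y_c$, and choose a chart by the sharp fs monoid $Q$ at that point. The functions $f_i$ are units on $V_c$. By \S\ref{logfacts}(a), after shrinking we can write
$$f_i=u_iq_i,\qquad u_i\in C'^\times,\quad q_i\in Q^{\rm gp}.$$
Let $P\subseteq Q^{\rm gp}\oplus M_c$ be the saturation of the monoid generated by $Q$ and the elements $(q_i,m_i)$ with $1\le i\le r$. It is an fs monoid with $P^{\rm gp}=Q^{\rm gp}\oplus M_c$. Set
$$R=C'\otimes_{\ZZ[Q]}\ZZ[P].$$
By \S\ref{logfacts}(c), $\Spec R$ is log smooth over $Y_c$. Hence it is log regular and normal, and the locus where its log structure is trivial is dense. This locus is
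$$\Spec\bigl(C'\otimes_{\ZZ[Q]}\ZZ[P^{\rm gp}]\bigr)=V_c\times\Spec\ZZ[M_c].$$
It follows that $(q,m)\mapsto q\chi^m$ identifies $R$ with a normal subring of $E$ whose total ring of fractions is $E$. By the definition of saturation, $R$ is integral over its subring
$$C'[q_1\chi^{m_1},\dots,q_r\chi^{m_r}]=C'[f_1\chi^{m_1},\dots,f_r\chi^{m_r}].$$
Comparing with Step 1, we obtain $W_Y=\Spec R$.

Step 3. \emph{The boundary.} It remains to check that $O=V_c\times\Spec\ZZ[M_c]$ is the complement of the preimage of $\cB_Y$. On $O$ the function $a_0=f_0\chi^{m_0}$ is invertible, so $O$ lies over both $\cU$ and $V$. Conversely, consider a point of $W_Y$ over both $\cU$ and $V$. The elements of $Q$ and the functions $a_1,\dots,a_r$ are invertible there. Hence so are all elements of $P$, and the point lies in $O$.
\end{proof}

\subsection{Existence of adapted models}

\subsubsection{Two theorems of Temkin}\label{temkin}
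The first is the tame distillation theorem \cite[Theorem 3.3.6]{Te17}. It says that any alteration of $Y_0$ can be enlarged to a tame Galois covering of a $\cP$-alteration of $Y_0$. The inertia group of a valuation lies in the inertia group of its center, so the theorem has the following consequence.

\begin{itemize}
\item[(T1)] For any finite extension $K^+/K$ there are finite extensions $K\subseteq K_1\subseteq K_2$ with $K^+\subseteq K_2$ such that $[K_1:K]$ is a product of primes from $\cP$, the extension $K_2/K_1$ is Galois, and the inertia group of every valuation of $K_2$ centered on $Y_0$ has order invertible in the residue field.
\end{itemize}

The second is \cite[Theorems 1.2.5 and 4.3.1]{Te17}, which uses \cite{CP19} when $S$ has dimension three.

\begin{itemize}
\item[(T2)] Assume that $\dim S\le 3$. Let $Y_1$ be an integral scheme of finite type over $S$ and let $Z_1\subsetneq Y_1$ be closed. Then there is a projective $\cP$-alteration $Y\to Y_1$ with $Y$ regular such that the preimage of $Z_1$ lies in an snc divisor $D$. If $S$ is integral and $Y_1$ dominates $S$, one can arrange in addition that $(Y,D)$ is log smooth over a pair $(S',D')$, where $S'\to S$ is a $\cP$-alteration, $S'$ is regular and $D'$ is an snc divisor.
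\end{itemize}

\begin{proposition}\label{existprop}
There exist a projective model $Y_1$ and a closed subset $Z_1\subsetneq Y_1$ with the following properties.

(i) The degree of the function field of $Y_1$ over $K$ is a product of primes from $\cP$.

(ii) If $Y\to Y_1$ is an alteration with $Y$ regular, and $D\subset Y$ is an snc divisor containing the preimage of $Z_1$, then $(Y,D)$ is adapted.

In particular, if $\dim S\le 3$, then there is an adapted model for which $\cX_Y\to\cX$ is a projective $\cP$-alteration.
\end{proposition}
\begin{proof}
By Lemma \ref{fieldlem} there is a finite Galois extension $K^+/K$ into which all the fields $K_c$ embed. Let $K_1\subseteq K_2$ be given by (T1), and let $Y_1$ be the normalization of $Y_0$ in $K_1$. Choose a dense open subscheme $V_1\subseteq Y_1$ such that, for each $c$, the normalization of $V_1$ in $K_c\otimes_KK_1$ is \'etale over $V_1$ and the coefficients of $c$ are units on it. Set $Z_1=Y_1\smallsetminus V_1$.

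Let $(Y,D)$ be as in (ii). Since $V$ is normal and maps to $V_1$, the scheme $V_c$ is the base change of the above \'etale covering of $V_1$. This gives (A1).

Each factor of $K_c\otimes_KL$ embeds over $L$ into a compositum $K_2L$. The latter is Galois over $L$, and its Galois group embeds into that of $K_2/K_1$. Let $v$ be a valuation of $K_2L$ lying over a component of $D$. Its restriction to $K_2$ is centered on $Y_0$, and the inertia group of $v$ embeds into the inertia group of this restriction. So its order is invertible in the residue field, and (A2) follows.

The last claim is obtained by applying (T2) to $(Y_1,Z_1)$.
\end{proof}

\begin{example}\label{examples}
(i) An extension of $K$ may be needed even for algebraic spaces. Let $C'\to C$ be a ramified cyclic covering of degree $p$ between smooth projective curves in characteristic $p$. Let $\cX$ be the quotient of $C'$ by the \'etale equivalence relation that identifies conjugate points away from the ramification locus. Then $K$ is the function field of $C$, and $\cX_C=\cX$. The morphism $\cX\to C$ is not log smooth for any choice of boundary, because $C'\to\cX$ is \'etale and $C'\to C$ is wildly ramified.

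(ii) Some condition on the stabilizers is needed. Over an algebraically closed field $k$ of characteristic different from $2$, let $X\subset\mathbb{A}^5$ be a non-degenerate quadric cone, and set $\cX=[X/({\rm SO}_5\times\GG_m)]$. There is a dense orbit, so $K=k$ and $\cX_Y=\cX$ for every model $Y$. The completed local ring at the vertex is factorial and singular. Hence $X$ is not log regular for any boundary.
\end{example}

\section{Alterations of stacks}

\subsection{The main theorem}

\subsubsection{Characteristic zero}\label{charzero}
Points of characteristic zero with other stabilizers will be handled by two further theorems of Temkin. A reduced quasi-excellent noetherian $\QQ$-scheme is resolved by a sequence of blowings up with centers over its singular locus \cite{Te12}. On a regular such scheme, the total transform of a finite ordered family of divisors is made snc by a sequence of blowings up with regular centers, which does not change the locus where the divisors are regular and cross normally \cite{Te18}. Both sequences are functorial for regular morphisms, and so they apply to stacks.

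\begin{theorem}\label{mainth}
Assume that $\dim S\le3$. Let $\cX$ be an integral stack and let $\cZ\subsetneq\cX$ be a closed substack.

(i) If the stabilizers at the closed points of positive characteristic are toral, then there is a projective alteration $h\colon\cX'\to\cX$ such that $\cX'$ is regular and $h^{-1}(\cZ)$ is the support of an snc divisor.

(ii) If these stabilizers are strictly toral, then $h$ can be chosen to be a $\cP$-alteration that preserves the generic stabilizer. This applies whenever $\cX$ has linearly reductive stabilizers or has a good moduli space.
\end{theorem}
\begin{proof}
Every point of positive characteristic specializes to a closed point of the same characteristic. By Lemma \ref{chartlem}, the assumption of (i) or (ii) therefore holds at all points of positive characteristic. In particular, (i) follows from (ii) and Proposition \ref{coverprop}; if there are no such points, then (ii) applies directly. The last sentence of (ii) follows from Nagata's theorem, since the closed points of a stack with a good moduli space have linearly reductive stabilizers \cite[Proposition 12.14]{Alp}.

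Let us construct $h$ under the assumption of (ii). Replacing $\cX$ by its normalized blowing up along $\cZ$, we can assume that $\cX$ is normal and $\cZ$ is a Cartier divisor. Let $\cX^\circ$ be the open substack of points with strictly toral stabilizers. All points of its closed complement $\cN$ have characteristic zero.

Step 1. \emph{Desingularization over $\cX^\circ$.} If $\cX^\circ$ is empty, set $\cX_1=\cX$. Otherwise apply Section \ref{structuresec} to $\cX^\circ$, choosing $\cU$ disjoint from $\cZ$. Proposition \ref{existprop} provides an adapted model $(Y,D)$ for which $\cX_Y\to\cX$ is a projective $\cP$-alteration. By Theorem \ref{structureth}, the open substack $\cX^\circ_Y\subseteq\cX_Y$ is log regular, with a boundary containing the preimage of $\cZ$.

Resolve $\cX^\circ_Y$ by Lemma \ref{toroidallem}. Extend the resolution to a projective modification $\cX_1\to\cX_Y$ by blowing up the closures of the centers and normalizing. Over $\cX^\circ$ the stack $\cX_1$ is regular, and the preimage of $\cZ$ is a Cartier divisor supported on an snc divisor. Hence its support is itself an snc divisor there.

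Step 2. \emph{Desingularization over $\cN$.} Resolve $\cX_1\otimes\QQ$ as in \S\ref{charzero}, and then apply the second sequence of \S\ref{charzero} to the irreducible components of the preimage of $\cZ$. By Step 1, all centers lie over $\cN$. Every prime number is invertible on each infinitesimal neighborhood of the preimage of $\cN$, so these neighborhoods do not change under $\otimes\,\QQ$. Thus the first center is a closed substack of $\cX_1$, and we can blow it up on $\cX_1$. The same applies to each later center.

We obtain a projective modification $\cX'\to\cX_1$ which is an isomorphism over $\cX^\circ$ and agrees with the characteristic zero desingularization over $\QQ$. So $\cX'$ is regular and the preimage of $\cZ$ is snc at every point. Finally, $\cX'$ is a modification of $\cX_Y$, or of $\cX$ if $\cX^\circ$ is empty. This gives the claims on the degree and on the generic stabilizer.
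\end{proof}

\subsection{Consequences}

\subsubsection{Group actions}
We return to the question with which we began.

\begin{corollary}\label{actioncor}
Assume that $\dim S\le3$. Let $G$ be a smooth affine $S$-group with connected fibers, acting on an integral separated $S$-scheme $X$ of finite type, and let $Z\subsetneq X$ be a $G$-stable closed subscheme. If the stabilizers at the points of positive characteristic are toral, then there is a projective $G$-equivariant alteration $X'\to X$ such that $X'$ is regular and the preimage of $Z$ is the support of an snc divisor. If they are strictly toral, for example if $G$ is a torus, then this can be taken to be a $\cP$-alteration.
\end{corollary}
\begin{proof}
The stack $\cX=[X/G]$ is integral and has affine diagonal. Apply Theorem~\ref{mainth} and set $X'=X\times_\cX\cX'$. This is a scheme, since it is projective over $X$. It is a $G$-torsor over $\cX'$, so it is regular, and it is irreducible because $G$ has geometrically irreducible fibers. The remaining properties are preserved by smooth base change.
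\end{proof}

\subsubsection{Log smooth reduction}
Proposition \ref{existprop} leaves us free to choose the alteration of $Y_1$. This gives a relative statement.

\begin{theorem}\label{logsmoothth}
Assume that $S$ is integral of dimension at most three. Let $\cX$ be an integral stack with strictly toral stabilizers that dominates $S$, and let $\cZ\subsetneq\cX$ be closed. Then there exist $\cP$-alterations $\cX'\to\cX$ and $S'\to S$ with regular sources, snc divisors $\cB'\subset\cX'$ and $D'\subset S'$, and a log smooth $S$-morphism $(\cX',\cB')\to(S',D')$, such that $\cB'$ contains the preimage of $\cZ$.
\end{theorem}
\begin{proof}
Normalize $\cX$ and choose $\cU$ disjoint from $\cZ$. Apply the second part of (T2) to the pair $(Y_1,Z_1)$ of Proposition \ref{existprop}. The resulting pair $(Y,D)$ is adapted and is log smooth over $(S',D')$. By Theorem \ref{structureth} and Lemma \ref{toroidallem}, we obtain a chain of log smooth morphisms
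$$(\cX',\cB')\to(\cX_Y,\cB_Y)\to(Y,D)\to(S',D'),$$
where $\cX'$ is regular and $\cB'$ is an snc divisor.
\end{proof}

\subsection{Resolution of singularities}
The field $K$ was extended for two purposes: to make the charts tame and to make the model regular. In the following situation neither requires an extension.

\begin{theorem}\label{resth}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $\cX$ be an integral stack over $k$ whose field of invariants has transcendence degree at most three, and let $\cZ\subsetneq\cX$ be closed. Assume that

(a) $\cX=[X/T]$ for a variety $X$ with an action of a torus $T$, or

(b) $\cX$ has a good moduli space $X$ which is a separated scheme.

Then there is a modification $\cX'\to\cX$ such that $\cX'$ is regular and the preimage of $\cZ$ is the support of an snc divisor.
\end{theorem}
\begin{proof}
Let $\cX_1$ be the normalized blowing up of $\cX$ along $\cZ$. We always choose $\cU\subseteq\cX_1$ disjoint from the preimage of $\cZ$. By Lemma \ref{toroidallem}, it suffices to find $(Y,D)$ with function field $K$ such that $((\cX_1)_Y,\cB_Y)$ is log regular. By \cite{CP08,CP19}, any variety of dimension at most three has a regular modification on which the preimage of a given proper closed subset lies in an snc divisor. So we can find a regular model $Y$ of $K$ with $Y\smallsetminus D$ as small as we wish.

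In case (a), take $S=\Spec k$. By Sumihiro's theorem \cite{Su}, a normal variety with a torus action is covered by stable affine open subsets. So $\cX_1$ is covered by charts which are open immersions, and $K_c=K$. Condition (A2) is then trivial, and (A1) holds once $Y\smallsetminus D$ is small enough. We conclude by Theorem \ref{structureth}.

In case (b), take $S=X$, which is of finite type over $k$ \cite[Theorem 4.16]{Alp}. By \cite[Theorem 4.12]{AHR20} there is a finite family of \'etale morphisms $X_i\to X$ covering $X$, with $X_i$ affine, such that
$$\cX\times_XX_i=[\Spec A_i/G_i]$$
for linearly reductive $k$-groups $G_i$. The stack $[\Spec A_i/G_i^0]$ is a Galois \'etale covering of $\cX\times_XX_i$ of degree prime to $p$. Embedding $G_i^0$ in a torus $T_i$, we can write it as $[W_i/T_i]$ with $W_i$ affine. Its pullback to $\cX_1$ is the quotient of a normalized blowing up of $W_i$ along a homogeneous ideal, so it is covered by open charts.

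Thus each connected component $\cC$ of $\cX_1\times_XX_i$ is covered by \'etale charts whose fields are Galois of degree prime to $p$ over the field of invariants of $\cC$. For these charts (A2) is automatic. Choose $\cU$ so small that its preimage in each $\cC$ is as in \S\ref{coefficients}. For a regular model $Y$ of $K$ over $X$, the components of $Y\times_XX_i$ are regular models over $X_i$ for the stacks $\cC$. They satisfy (A1) once $Y\smallsetminus D$ is small enough, since an \'etale morphism of finite type takes nowhere dense closed subsets to nowhere dense subsets.

The formation of $(\cX_1)_Y$ commutes with the \'etale base changes $X_i\to X$. Theorem \ref{structureth}, applied over each $X_i$, now shows that $((\cX_1)_Y,\cB_Y)$ is log regular.
\end{proof}

\end{document}
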